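\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\Ls}{\mathscr L}
\newcommand{\de}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

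\begin{document}

\title[Optimal partitions for the planar $p$-Laplacian]{Regularity of optimal partitions and unique continuation for the planar $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of planar $p$-eigenvalue optimal partitions for every $p\in(1,\infty)$, every number of chambers and every component-wise increasing norm. The chambers fill the domain and are separated by regular arcs, which meet with equal angles at finitely many points, where the eigenfunctions vanish to an explicit order. The same argument gives strong unique continuation and Courant's nodal domain theorem for the eigenfunctions of the $p$-Laplacian in the plane.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectral partition problems}

Let $\Omega\subset\R^d$ be bounded, open and connected, and let $p\in(1,\infty)$. The \emph{first $p$-eigenvalue} of a measurable set $E\subset\Omega$ is
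\[
\lambda_{1,p}(E)=\inf\Big\{\int_\Omega|\nabla u|^p\de x:\ u\in W^{1,p}_0(\Omega),\ u=0\text{ a.e.\ in }\Omega\setminus E,\ \|u\|_{L^p}=1\Big\}.
\]
Fix $N\ge2$. By an \emph{$N$-set} we mean a tuple $\E=(\E_1,\dots,\E_N)$ of essentially disjoint subsets of $\Omega$, the \emph{chambers}, each with finite first $p$-eigenvalue. For a \emph{reference function} $\Phi\colon[0,\infty)^N\to[0,\infty)$, one looks for the minimizers of
\begin{equation}\label{eq:L}\tag{$\Ls_p$}
\Ls^{\Phi,N}_{1,p}(\Omega)=\inf\big\{\Phi\big(\lambda_{1,p}(\E_1),\dots,\lambda_{1,p}(\E_N)\big):\ \E\text{ is an $N$-set}\big\}.
\end{equation}
This problem was studied by Bobkov and Parini \cite{BP} for $\Phi=\|\cdot\|_\infty$, and by Saracco and Stefani \cite{SS} for general $\Phi$. (The Sobolev space used in \cite{SS} agrees with ours if $\Omega$ is Lipschitz.) Minimizers exist, by the direct method, when $\Phi$ is lower semicontinuous, coercive and increasing. As $p\to1^+$ one recovers the $N$-Cheeger problem. Our only assumption on the reference function is
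\begin{equation}\label{eq:Phi}\tag{$\Phi$}
\Phi(a)<\Phi(b)\quad\text{whenever } a_i<b_i\text{ for all }i=1,\dots,N.
\end{equation}
It holds for each component-wise increasing norm, including the sum and the maximum.

\subsection{Previous results and main aim}

The shape of the minimizers is understood for two exponents. For $p=1$, the chambers are almost minimizers of the perimeter \cite{Ca,BP,SS}, and their planar structure is the starting point of the honeycomb theorem of \cite{BF}. For $p=2$, the theory is due to Conti, Terracini and Verzini \cite{CTV}, to Caffarelli and Lin \cite{CL07,CL08} and, in the plane, to Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT}, who showed that the interface consists of regular arcs meeting with equal angles. We refer to \cite{OV1,OV2} for recent developments.

For the remaining exponents, \cite{BP,SS} provide measurable minimizers, and \cite{SS} bounded eigenfunctions. We know of no description of the interface. The theory for $p=2$ rests on Almgren's frequency formula, which has no known counterpart for $p\ne2$.

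The difficulty is already present for $N=2$ and $\Phi=\|\cdot\|_\infty$, where the nodal domains of a second eigenfunction are optimal. Indeed, unique continuation for $p$-eigenfunctions is a long-standing problem \cite{Lq}. In the plane it is classical for $p$-harmonic functions \cite{BI,Al,Ma}, and there are partial results and extensions to drift terms \cite{GM,GK}, but we have not found it for the eigenvalue equation. For lack of it, Dr\'abek and Robinson \cite{DR} could bound the number of nodal domains of a $k$-th eigenfunction only by $2k-2$, rather than by $k$; the case $k=2$ is in \cite{CFG}.

Our aim is to settle these questions in the plane, for all $p\in(1,\infty)$.

\subsection{Main results}

We call a relatively closed subset $\Gamma$ of a planar open set an \emph{equiangular network} if, near each $x\in\Gamma$, it consists of $m(x)\ge2$ otherwise disjoint arcs issuing from $x$, of class $C^1$ up to $x$, whose consecutive tangents form the angle $2\pi/m(x)$. The points with $m(x)\ge3$ are the \emph{junctions}.

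For $m\ge2$ we set $\alpha_p(m)=1+\beta$, where $\beta$ is the non-negative root of
\begin{equation}\label{eq:beta}
4(m-1)(p-1)\beta^2=(m-2)^2(1+p\beta).
\end{equation}
Thus $\alpha_p(2)=1$ and $\alpha_2(m)=m/2$. We say that $U\ge0$ \emph{has an expansion} at $x\in\Gamma$ if
\begin{equation}\label{eq:expansion}
U(x+re^{i\vartheta})=r^{\alpha}|\phi(\vartheta)|+O(r^{\alpha+\delta})\quad\text{as }r\to0^+,\qquad\alpha=\alpha_p(m(x)),
\end{equation}
for some $\delta>0$ and some smooth $\phi$ whose zeros are simple and are the tangent directions of $\Gamma$ at $x$.

\begin{theorem}[Regularity of minimizers]\label{thm:main}
Let $d=2$ and let \eqref{eq:Phi} hold. Let $\E$ be a minimizer of \eqref{eq:L}, and let $u_i\ge0$ attain $\lambda_{1,p}(\E_i)$.
\begin{enumerate}[label=(\roman*)]
\item Each $u_i$ is locally Lipschitz. The open set $D_i=\{u_i>0\}$ is connected and equals $\E_i$ up to a negligible set.
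\item The set $\Gamma=\Omega\setminus\bigcup_iD_i$ is an equiangular network, of class $C^2$ away from the junctions. Each arc separates two different chambers, and
\[
\sum_{x\in\Gamma}\big(m(x)-2\big)\le2N-4.
\]
\item There are $c_i>0$ such that $U=\sum_ic_iu_i$ has an expansion at every point of $\Gamma$. On an arc separating $D_i$ from $D_j$ one has $c_i|\nabla u_i|=c_j|\nabla u_j|>0$.
\item If $\partial\Omega$ is of class $C^3$, then each $u_i$ is Lipschitz in $\overline\Omega$ and $\overline\Gamma$ is a finite union of compact $C^1$ arcs. These reach $\partial\Omega$ at finitely many points, where they divide the straight angle into equal parts.
\end{enumerate}
\end{theorem}

\begin{theorem}[Strong unique continuation]\label{thm:ucp}
Let $G\subset\R^2$ be open and connected. Let $u\in W^{1,p}_\loc(G)$, $u\not\equiv0$, be such that $\Delta_pu$ is a function with
\begin{equation}\label{eq:ineq}
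|\Delta_pu|\le C\big(|u|^{p-1}+|\nabla u|^{p-1}\big)\quad\text{a.e.\ in }G.
\end{equation}
Then $\{u=0\}$ is an equiangular network, all the integers $m(x)$ are even, and $|u|$ has an expansion at each zero. In particular, $u$ vanishes nowhere to infinite order, and $\{u=|\nabla u|=0\}$ is discrete.
\end{theorem}

Let $\lambda_{k,p}(\Omega)$ be the $k$-th variational Dirichlet eigenvalue of the $p$-Laplacian, see \eqref{eq:var}.

\begin{theorem}[Courant's theorem]\label{thm:courant}
Let $d=2$. An eigenfunction with eigenvalue $\lambda\le\lambda_{k,p}(\Omega)$ has at most $k$ nodal domains. If $k\ge2$, its nodal set satisfies $\sum_x(m(x)-2)\le2k-4$.
\end{theorem}

For $d\ge3$ we only obtain the Lipschitz regularity of the eigenfunctions, for smooth $\Phi$ (Remark~\ref{rem:higher}). The structure of the interface is left open in that case.

\subsection{Organization of the paper}

Section~\ref{sec:notation} collects definitions and known tools. In Section~\ref{sec:lip} we derive extremality conditions and a Lipschitz bound. Section~\ref{sec:zero} is the core of the paper. There, the frequency formula is replaced by the $p$-Hopf differential $F=|\nabla U|^{p-2}(U_x-iU_y)^2$. It does not see the sign of $\nabla U$, so it makes sense for any number of phases. Although $F$ alone does not solve a closed differential inequality, the pair $(F,U^p)$ solves a linear Beltrami system with bounded coefficients, and this makes its zeros isolated. In Section~\ref{sec:reg} we prove Theorem~\ref{thm:main}, and in Section~\ref{sec:eig} we treat eigenfunctions.

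Several ingredients are borrowed. For $p=2$, the Hopf differential is a standard tool for harmonic maps into trees \cite{Wo}, and the extremality inequalities go back to \cite{CTV}. The Lipschitz bound adapts the method of Ishii and Lions \cite{IL,IJS}. We use the Carleman--Bers--Vekua similarity principle in its version for systems, as in \cite{FHS}. The hodograph transformation and the exponents $\alpha_p(m)$ come from the study of $p$-harmonic functions in \cite{Ar,IM}. That unique continuation would imply Courant's theorem was observed in \cite{DR}.

\section{Notation and definitions}\label{sec:notation}

\subsection{Notation}

We write $p'=p/(p-1)$, $\Delta_pu=\Div(|\nabla u|^{p-2}\nabla u)$ and
\[
R(u)=\frac{\|\nabla u\|_{L^p}^p}{\|u\|_{L^p}^p},\qquad T(u)=p|\nabla u|^{p-2}\nabla u\otimes\nabla u-|\nabla u|^pI,
\]
with $T(u)=0$ where $\nabla u=0$. We identify $\R^2$ with $\C$, and $\partial,\db$ are the Wirtinger derivatives. The letters $C,\delta,\gamma$ denote positive constants that may change from line to line, and $a\asymp b$ means $a/C\le b\le Ca$.

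A field $X\in C^1_c(\R^d;\R^d)$ is \emph{admissible} if its flow $\psi_t$ maps $\Omega$ onto itself. For $u\in W^{1,p}_0(\Omega)$ and $u^t=u\circ\psi_t^{-1}$, at $t=0$ we have
\begin{equation}\label{eq:inner}
\frac{\mathrm d}{\mathrm dt}u^t=-X\cdot\nabla u\ \text{ in }L^p,\qquad\frac{\mathrm d}{\mathrm dt}\int|\nabla u^t|^p\de x=-\int T(u):DX\de x.
\end{equation}

\subsection{Pareto minimizers}

An \emph{$N$-function} is a tuple $u=(u_1,\dots,u_N)$ of non-negative, non-zero functions in $W^{1,p}_0(\Omega)$ with $u_iu_j=0$ a.e.\ for $i\ne j$. It is \emph{normalized} if $\|u_i\|_{L^p}=1$ for all $i$. For any tuple we put $\hat u_i=u_i-\sum_{j\ne i}u_j$.

\begin{definition}[Pareto minimizer]
An $N$-function $u$ is a \emph{Pareto minimizer} if every $N$-function $v$ with $R(v_i)\le R(u_i)$ for all $i$ satisfies $R(v_i)=R(u_i)$ for all $i$.
\end{definition}

For every $N$-function $u$ there is a Pareto minimizer $v$ with $R(v_i)\le R(u_i)$ for all $i$. It suffices to minimize $\sum_iR(v_i)$ under these constraints.

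\subsection{Almost stationary functions}

\begin{definition}[Almost stationary function]\label{def:stat}
Let $G\subset\R^2$ be open. A function $U\colon G\to[0,\infty)$ is \emph{almost stationary} if it is locally Lipschitz, of class $C^1$ in $\{U>0\}$, and
\begin{equation}\label{eq:stat}
\Big|\int T(U):DX\de x\Big|\le C\int\big(|\nabla U|^p+U^p\big)|X|\de x\quad\text{for all }X\in C^1_c(G;\R^2).
\end{equation}
\end{definition}

\subsection{Quasiregular maps}

We use the following facts, for which we refer to \cite{AIM}.
\begin{enumerate}[label=(Q.\arabic*)]
\item\label{Q1} Let $\mathcal C$ be the Cauchy transform, so that $\db\mathcal C\omega=\omega$, and let $\mathcal B=\partial\mathcal C$. The norm of $\mathcal B$ on $L^q(\C)$ tends to $1$ as $q\to2$. If $q>2$ and $\omega\in L^q$ is supported in a disc of radius $\rho$, then $\mathcal C\omega\in W^{1,q}_\loc$ is H\"older continuous, and $|\mathcal C\omega|\le C\rho^{1-2/q}\|\omega\|_{L^q}$ on that disc.
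\item\label{Q2} If $\|\mu\|_{L^\infty}<1$, the equation $\db f=\mu\,\partial f$ has a solution $\chi$ which is a quasiconformal homeomorphism of $\C$. Every $W^{1,2}_\loc$ solution on an open set is a holomorphic function of $\chi$.
\item\label{Q3} Quasiconformal maps and their inverses are locally H\"older continuous and locally quasisymmetric, preserve negligible sets, and are a.e.\ differentiable with positive Jacobian. Bounded quasiregular maps satisfy interior H\"older estimates depending only on the bound and on the distortion.
\end{enumerate}

\section{Extremality conditions and Lipschitz regularity}\label{sec:lip}

In this section the dimension $d$ is arbitrary.

\subsection{Extremality conditions}

\begin{proposition}[Multipliers]\label{prop:mult}
Let $u$ be a normalized Pareto minimizer and let $\tau_i=R(u_i)$. There are $c_i\ge0$, not all zero, such that $w_i=c_iu_i$, $f_i=\tau_iw_i^{p-1}$ and $U=\sum_iw_i$ satisfy, weakly in $\Omega$,
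\begin{equation}\label{eq:extr}
-\Delta_pw_i\le f_i,\qquad-\Delta_p\hat w_i\ge f_i-\sum_{j\ne i}f_j,
\end{equation}
and, for every admissible $X$,
\begin{equation}\label{eq:statw}
\int T(U):DX\de x=p\sum_i\int f_i\nabla w_i\cdot X\de x.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: penalization.} Put $\pi_i(v)=\|v/\|v\|_{L^p}-u_i\|_{L^p}^p$. This is a $0$-homogeneous $C^1$ function on $L^p\setminus\{0\}$. By the direct method, the functional
\[
J_k(v)=\sum_i\exp\Big(k\big(R(v_i)+\pi_i(v_i)-\tau_i\big)\Big)
\]
has a minimizer $v^k$ among $N$-functions, which we take normalized. As $J_k(u)=N$, we have $R(v^k_i)+\pi_i(v^k_i)\le\tau_i+k^{-1}\log N$. Any weak limit $v$ thus satisfies $R(v_i)+\pi_i(v_i)\le\tau_i$, and Pareto minimality gives $v=u$. Moreover $R(v^k_i)\to\tau_i$, so $v^k\to u$ strongly in $W^{1,p}$.

Choose $c_i^k>0$ such that $(c_i^k)^p$ is proportional to the $i$-th term of $J_k(v^k)$ and $\sum_i(c_i^k)^p=1$. Along a subsequence, $c_i^k\to c_i$. The tuple $w^k_i=c^k_iv^k_i$ also minimizes $J_k$. Set
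\[
f^k_i=R(v_i^k)(w_i^k)^{p-1}-\tfrac1p(c_i^k)^{p-1}\pi_i'(v^k_i).
\]
The last term tends to $0$ in $L^{p'}$ as $k\to\infty$.

\emph{Step 2: variations.} We fix $k$ and omit it from the notation. Let $w^t$, for small $t>0$, be $N$-functions converging to $w$ in $W^{1,p}$, with $\|w^t-w\|_{L^p}=O(t)$. Put $e_i(t)=\|\nabla w^t_i\|_{L^p}^p-\|\nabla w_i\|_{L^p}^p$. Since $J_k$ is a $C^1$ function of the energies and of $w\in L^p$, minimality and the choice of $c_i$ give
\begin{equation}\label{eq:first}
0\le\sum_i(1+o(1))\,e_i(t)-p\sum_i\int f_i\,(w^t_i-w_i)\de x+o(t).
\end{equation}

Let $0\le\varphi\in C^\infty_c(\Omega)$. First replace only $w_j$, by $(w_j-t\varphi)_+$. Then
\[
e_j(t)\le\|\nabla(w_j-t\varphi)\|_{L^p}^p-\|\nabla w_j\|_{L^p}^p\le Ct,
\]
while \eqref{eq:first} gives $e_j(t)\ge-Ct$. Dividing \eqref{eq:first} by $t$, we find $-\Delta_pw_j\le f_j\mathbf 1_{\{w_j>0\}}$.

Next take $w^t_i=(\hat w_i+t\varphi)_+$ and $w^t_j=(w_j-t\varphi)_+$ for all $j\ne i$. This is an $N$-function with $\hat w^t_i=\hat w_i+t\varphi$. Hence
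\[
\sum_le_l(t)=\|\nabla(\hat w_i+t\varphi)\|_{L^p}^p-\|\nabla\hat w_i\|_{L^p}^p=O(t).
\]
We already know that $e_j(t)=O(t)$ for $j\neq i$, so $e_i(t)=O(t)$ too. Now \eqref{eq:first} yields
\[
-\Delta_p\hat w_i\ge f_i\mathbf 1_{\{\hat w_i\ge0\}}-\sum_{j\ne i}f_j\mathbf 1_{\{w_j>0\}}.
\]
Finally, $w^t=w\circ\psi_{\pm t}^{-1}$ and \eqref{eq:inner} give \eqref{eq:statw} at level $k$, because $T(U)=\sum_iT(w_i)$. By strong convergence, the three relations pass to the limit as $k\to\infty$.
\end{proof}

\subsection{Lipschitz regularity}

\begin{lemma}[Lipschitz bound]\label{lem:lip}
Let $w_i\in W^{1,p}(B_1)$, $i=1,\dots,N$, satisfy $0\le w_i\le1$, $w_iw_j=0$ for $i\ne j$, and, weakly, $\Delta_pw_i\ge-1$ and $\Delta_p\hat w_i\le1$. Then each $w_i$ is continuous, and $|\nabla w_i|\le C(d,p)$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: continuity.} Let $v$ be bounded with $\Delta_pv\le1$, and let $m_r$ be its essential infimum on $B_r(x)$. By the weak Harnack inequality \cite{Tr}, for some $s>0$ the $L^s$ mean of $v-m_{2r}$ on $B_r(x)$ is at most $C(m_r-m_{2r}+r^{p'})$. So $v$ has an approximate limit at every $x$, equal to its essential lower limit.

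We apply this to $-w_i$ and to $\hat w_i$. The approximate limit $a_i$ of $w_i$ at $x$ is its essential upper limit, and at most one $a_i$ is positive. If $a_i>0$, then the essential lower limit of $\hat w_i\le w_i$ equals $a_i$. Hence, whether or not $a_i>0$, the function $w_i$ has an essential limit at $x$. This proves continuity.

By comparison, the differential inequalities also hold in the viscosity sense, for test functions with non-zero gradient \cite{JLM}. For such functions,
\[
\Delta_p\varphi=|\nabla\varphi|^{p-2}\tr\big(\sigma(\nabla\varphi)^2D^2\varphi\big),\qquad\sigma(\xi)=I+(\sqrt{p-1}-1)\frac{\xi\otimes\xi}{|\xi|^2}.
\]

\emph{Step 2: doubling the variables.} Put $\mathsf d(x,y)=\sum_i|w_i(x)-w_i(y)|\le2$. Let $\omega(r)$ be either $r^{1/2}$ or $r-r^{3/2}$, for $0\le r\le1/4$. Given $x_0\in B_{3/4}$, $K=128$ and a large $L$, suppose that
\[
\mathsf d(x,y)-L\omega(|x-y|)-K|x-x_0|^2-K|y-x_0|^2
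\]
has a positive maximum over $x,y\in\overline{B_{1/8}(x_0)}$. It is attained at an interior pair $(x,y)$, with $r=|x-y|>0$ and
\begin{equation}\label{eq:apriori}
L\omega(r)\le2,\qquad K|x-x_0|^2+K|y-x_0|^2\le\mathsf d(x,y).
\end{equation}
By symmetry we may assume $w_i(x)\ge\sum_jw_j(y)$ and $w_i(x)>0$ for some $i$. Then $\mathsf d(x,y)=w_i(x)-\hat w_i(y)$, and $\mathsf d(x',y')\ge w_i(x')-\hat w_i(y')$ for $x'$ close to $x$. So $(x,y)$ is still a local maximum if $\mathsf d$ is replaced by this difference of a subsolution and a supersolution.

Write $e=(x-y)/r$, $\Pi=I-e\otimes e$, $H=L\omega''(r)\,e\otimes e+L\omega'(r)\Pi/r$, and
\[
\xi_x=L\omega'(r)e+2K(x-x_0),\qquad\xi_y=L\omega'(r)e-2K(y-x_0).
\]
For large $L$ we have $|\xi_x|\asymp|\xi_y|\asymp L\omega'$, and both norms exceed $1$. The theorem on sums \cite[Th.~3.2]{CIL} gives symmetric matrices $M_x,M_y$ with
\begin{equation}\label{eq:sums}
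M_xa\cdot a-M_yb\cdot b\le H(a-b)\cdot(a-b)+|a|^2+|b|^2\quad\text{for all }a,b\in\R^d,
\end{equation}
such that $(\xi_x,M_x+2KI)$ is a limiting superjet of $w_i$ at $x$ and $(\xi_y,M_y-2KI)$ is a limiting subjet of $\hat w_i$ at $y$. Since $|\xi|^{2-p}\le|\xi|$ for $|\xi|\ge1$, it follows that
\[
\tr\big(\sigma(\xi_x)^2M_x\big)-\tr\big(\sigma(\xi_y)^2M_y\big)\ge-C(1+L\omega').
\]
Apply \eqref{eq:sums} to the columns of $\sigma(\xi_x)$ and of $\sigma(\xi_y)(I-2e\otimes e)$, and call $S$ the difference of these two matrices. The left-hand side above is then at most
\[
L\omega''|S^Te|^2+\frac{L\omega'}r|\Pi S|^2+C.
\]
By \eqref{eq:apriori}, $|S-2\sqrt{p-1}\,e\otimes e|\le C\,\mathsf d(x,y)^{1/2}/(L\omega')$. As $\omega''<0$, for large $L$ we arrive at
\begin{equation}\label{eq:IL}
L|\omega''(r)|\le C\Big(1+L\omega'(r)+\frac{\mathsf d(x,y)}{rL\omega'(r)}\Big).
\end{equation}

\emph{Step 3: conclusion.} For $\omega=r^{1/2}$ we have $r\le4/L^2$, and \eqref{eq:IL} fails for large $L$. So the maximum is not positive. Taking $x=x_0$, we deduce that $\mathsf d(x,y)\le C|x-y|^{1/2}$ in $B_{3/4}$.

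Now let $x_0\in B_{1/2}$ and $\omega=r-r^{3/2}$. Then $r\le4/L$, and \eqref{eq:IL} becomes $Lr^{-1/2}\le C(1+L+r^{-1/2}/L)$. This again fails for large $L$, and the Lipschitz bound follows.
\end{proof}

\begin{corollary}\label{cor:lip}
The functions $w_i$ of Proposition~\ref{prop:mult} are bounded and locally Lipschitz. They are of class $C^1$ in $\{w_i>0\}$. If $\partial\Omega$ is of class $C^2$, they are Lipschitz in $\overline\Omega$.
\end{corollary}

\begin{proof}
The first inequality in \eqref{eq:extr} gives $w_i\in L^\infty(\Omega)$, by Moser's iteration. Rescaling Lemma~\ref{lem:lip}, we get
\[
|\nabla w_i|\le C\Big(r^{-1}\sup_{B_r(x)}U+r^{1/(p-1)}\Big)\quad\text{in }B_{r/2}(x),\text{ whenever }B_r(x)\subset\Omega.
\]
In the open set $\{w_i>0\}$, \eqref{eq:extr} reads $-\Delta_pw_i=f_i$, so $w_i$ is $C^1$ there \cite{DB,To}. If $\partial\Omega$ is $C^2$, comparison with a radial barrier around an exterior ball gives $w_i\le C\dist(\cdot,\partial\Omega)$. The gradient bound is then uniform.
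\end{proof}

\begin{remark}[Higher dimensions]\label{rem:higher}
Let $\Phi$ be $C^1$ with positive partial derivatives. Step~2 in the proof of Proposition~\ref{prop:mult} then applies directly to $\Phi(R(v_1),\dots,R(v_N))$, with no penalization and with $c_i^p=\partial_i\Phi(\tau)>0$. So, in every dimension, the eigenfunctions of a minimizer of \eqref{eq:L} are locally Lipschitz, and \eqref{eq:L} has a minimizer with open chambers.
\end{remark}

\section{The zero set of an almost stationary function}\label{sec:zero}

From now on $d=2$. This section is devoted to the following result.

\begin{theorem}[Structure of the zero set]\label{thm:local}
Let $U\not\equiv0$ be almost stationary in a connected open set $G$. Then $\Gamma=\{U=0\}$ is an equiangular network, and $U$ has an expansion at each of its points. Near a point with $m(x)=2$ one has $U=|v|$, with $v\in C^{1,\delta}$ and $\nabla v\ne0$.
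\end{theorem}

\subsection{The $p$-Hopf differential}

We set
\[
F=|\nabla U|^{p-2}(U_x-iU_y)^2,\qquad Z=(F,U^p)\in\C^2,\qquad\kappa=\frac2p-1.
\]
Note that $|F|=|\nabla U|^p$ and $|\kappa|<1$.

\begin{lemma}[Equation for $F$]\label{lem:F}
We have $F\in W^{1,2}_\loc(G)$ and
\begin{equation}\label{eq:F}
\db F-\kappa\,\partial|F|=h,\qquad|h|\le C|Z|\quad\text{a.e.\ in }G.
\end{equation}
\end{lemma}

\begin{proof}
The entries of $T=T(U)$ are
\[
T_{11}=\tfrac p2\re F+\tfrac{p-2}2|F|,\qquad T_{22}=-\tfrac p2\re F+\tfrac{p-2}2|F|,\qquad T_{12}=-\tfrac p2\im F.
\]
Hence $(\Div T)_1-i(\Div T)_2=p(\db F-\kappa\,\partial|F|)$, and \eqref{eq:stat} gives \eqref{eq:F} in the sense of distributions.

Let $f=\eta F$, with $0\le\eta\in C^\infty_c(G)$. Since $Z$ is locally bounded, $f\in L^2$ and $h'=\db f-\kappa\,\partial|f|\in L^2$. The symbols of $\partial$ and $\db$ have the same modulus. So Plancherel's theorem gives, for the differences $\delta_yf=f(\cdot+y)-f$,
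\[
\|\delta_yf\|_{L^2}\le|\kappa|\,\big\|\delta_y|f|\big\|_{L^2}+C|y|\,\|h'\|_{L^2}\le|\kappa|\,\|\delta_yf\|_{L^2}+C|y|\,\|h'\|_{L^2}.
\]
As $|\kappa|<1$, we conclude that $f\in W^{1,2}$.
\end{proof}

\begin{lemma}[Isolated zeros]\label{lem:sim}
The function $F$ has a locally H\"older continuous representative, and the zeros of $Z$ are isolated. If $Z(0)=0$, there are an integer $n\ge1$ and a quasiconformal map $\chi$, with $\chi(0)=0$, such that $F/\chi^n$ extends continuously to the origin with a non-zero value. Moreover, $|Z|\le2|F|$ near the origin.
\end{lemma}

\begin{proof}
Since $|\partial|F||\le\frac12(|\partial F|+|\db F|)$, \eqref{eq:F} implies $|\db F|\le k|\partial F|+C|Z|$, with $k=|\kappa|/(2-|\kappa|)<1$. So $|\db F-\mu\,\partial F|\le C|Z|$ for some measurable $\mu$ with $|\mu|\le k$. By Young's inequality,
\[
|\nabla U^p|=p\,U^{p-1}|\nabla U|\le C|Z|.
\]
Therefore
\[
\db Z-\mu\,\partial Z=AZ
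\]
for a bounded measurable complex $2\times2$ matrix $A$.

Fix a point of $G$, say the origin, and set $\mu$ and $A$ equal to zero outside a small disc $B_\rho$. By \ref{Q1}, we can choose $q>2$ with $k\|\mathcal B\|_{L^q\to L^q}<1$. For small $\rho$, the map $\omega\mapsto\mu\,\mathcal B\omega+A(I+\mathcal C\omega)$ is a contraction on matrix-valued functions in $L^q(B_\rho)$. Its fixed point satisfies $\|\omega\|_{L^q}\le C\rho^{2/q}$. Thus $M=I+\mathcal C\omega\in W^{1,q}(B_\rho)$ solves $\db M-\mu\,\partial M=AM$, and $|M-I|\le C\rho$.

It follows that $M^{-1}Z$ belongs to $W^{1,2}(B_\rho)$ and is annihilated by $\db-\mu\,\partial$. By \ref{Q2},
\[
Z=M\,\mathcal H(\chi)\quad\text{in }B_\rho,
\]
with $\chi$ quasiconformal, $\chi(0)=0$, and $\mathcal H$ holomorphic with values in $\C^2$. So $Z$ is H\"older continuous, and either it vanishes identically in $B_\rho$ or its zeros there are isolated. Since $G$ is connected and $U\not\equiv0$, the first case never occurs.

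If $Z(0)=0$, let $n$ be the order of $\mathcal H$ at $0$. Then $Z/\chi^n$ has a non-zero limit at the origin. As $U(0)=0$, quasisymmetry gives
\[
U(z)^p\le|z|^p\sup_{B_{|z|}}|F|\le C|z|^p\sup_{B_{|z|}}|\chi|^n\le C|z|^p|\chi(z)|^n.
\]
Hence the second component of that limit vanishes, and the remaining claims follow.
\end{proof}

\subsection{Regular points}

Where $F\ne0$, the complex number
\begin{equation}\label{eq:V}
V=|F|^{1/p}e^{-\frac i2\arg F}
\end{equation}
has locally two H\"older continuous determinations. Regarding $V$ as a vector, we have $\nabla U=\pm V$ almost everywhere, and everywhere in $\{U>0\}$.

\begin{lemma}[Signed primitive]\label{lem:sign}
Let $V$ be a continuous determination of \eqref{eq:V} near a point where $F\neq0$. In a neighborhood of that point there is a unique $v\in C^{1,\delta}$ with $|v|=U$ and $\nabla v=V$.
\end{lemma}

\begin{proof}
Uniqueness is clear, and so is existence at the points where $U>0$. Assume then that $U(0)=0$ and, after a rotation, that $V_1\ge c>0$ in a square centered at the origin.

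In $\{U>0\}$, the sign in $\nabla U=\pm V$ is locally constant. So, on each horizontal segment of the square, $U$ is strictly monotone on each interval of positivity, with $|\partial_1U|\ge c$. Consequently, the zeros on that segment form an interval, possibly empty. For almost every segment this interval has zero length, because $|\partial_1U|\ge c$ a.e. On such a segment, the maximum of $U$ over any interval of length $\ell$ is at least $c\ell/2$. By continuity this holds on every segment, so each segment contains at most one zero.

In particular, $U(\pm r,0)>0$ and $\pm\partial_1U(\pm r,0)>0$ for a small $r>0$. These inequalities persist at $(\pm r,y)$ for small $|y|$. So the corresponding segment contains exactly one zero $(g(y),y)$, and $g$ is continuous since its graph is closed. The function $v=\operatorname{sign}(x-g(y))\,U$ is Lipschitz, and $\nabla v=V$ a.e. Hence $v\in C^{1,\delta}$.
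\end{proof}

At a point of $\Gamma$ where $Z\ne0$ we have $F\ne0$. There, Lemma~\ref{lem:sign} proves Theorem~\ref{thm:local}, with $m=2$.

\subsection{Singular points}

\begin{proof}[End of the proof of Theorem~\ref{thm:local}]
Let $Z(0)=0$, and let $n\ge1$ be as in Lemma~\ref{lem:sim}. We shall prove the claims at the origin, with $m=n+2$.

\emph{Step 1: removing the right-hand side.} In a small disc $B$ around the origin, $h/F$ is bounded. We solve
\[
\db s-\kappa\frac{|F|}F\,\partial(\re s)=\frac hF\quad\text{in }B,
\]
in the form $s=\mathcal C\omega-\mathcal C\omega(0)$, with $\omega\in L^q(B)$. This is possible for $q>2$ close to $2$, because $\partial(\re s)=\frac12(\mathcal B\omega+\bar\omega)$ and $|\kappa|<1$. By \ref{Q1}, $|s(z)|\le C|z|^\gamma$. By \eqref{eq:F}, the function $\tilde F=Fe^{-s}\in W^{1,2}(B)$ satisfies
\begin{equation}\label{eq:G}
\db\tilde F=\kappa e^{-i\im s}\,\partial|\tilde F|.
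\end{equation}
So $\tilde F$ is quasiregular, and its local degree at the origin is $n$. By \ref{Q2}, near the origin $\tilde F=\zeta^n$, with $\zeta$ quasiconformal and $\zeta(0)=0$.

\emph{Step 2: hodograph transformation.} Write $\zeta=e^{t+i\theta}$, and regard $z$ as a function of $(t,\theta)$, for $t\le t_0$. If $J$ is the Jacobian of $(t,\theta)$ with respect to $z$, then a.e.
\[
2\db t=-iJz_\theta,\qquad2\db\theta=iJz_t,\qquad2\partial t=iJ\bar z_\theta.
\]
Thus \eqref{eq:G} becomes
\[
z_t+iz_\theta+i\kappa e^{-i(n\theta+\im s)}\bar z_\theta=0.
\]
Put $z=e^{-in\theta/2}(W_1+iW_2)$, with $W_1,W_2$ real. Using $1+\kappa=2/p$ and $1-\kappa=2/p'$, we obtain
\begin{equation}\label{eq:hodo}
\partial_tW_1+\frac n{p'}W_1=\frac2{p'}\partial_\theta W_2+e_1,\qquad\partial_tW_2+\frac npW_2=-\frac2p\partial_\theta W_1+e_2,
\end{equation}
where $|e_1|+|e_2|\le C|s||z_\theta|\le Ce^{\gamma t}|z_\theta|$ by \ref{Q3}. In terms of $\mathbf y=(\sqrt{p'}W_1,\sqrt pW_2)$, this reads $\mathbf y_t=\mathcal A\mathbf y+\mathbf e$, with
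\[
\mathcal A=\begin{pmatrix}-n/p'&\frac2{\sqrt{pp'}}\partial_\theta\\-\frac2{\sqrt{pp'}}\partial_\theta&-n/p\end{pmatrix},\qquad\mathbf y(t,\theta+2\pi)=(-1)^n\mathbf y(t,\theta).
\]
The operator $\mathcal A$ is self-adjoint and has discrete spectrum. Its eigenvalues are the roots of
\begin{equation}\label{eq:sigma}
\Big(\sigma+\frac np\Big)\Big(\sigma+\frac n{p'}\Big)=\frac{4j^2}{pp'},\qquad0\le j\in\frac n2+\mathbb Z.
\end{equation}
There is a positive root only for $j>n/2$, and it is then unique and strictly increasing in $j$. The corresponding solutions of the unperturbed system are
\begin{equation}\label{eq:mode}
z_0(t,\theta)=c\,e^{\sigma t}e^{-in\theta/2}(\cos\psi+i\varrho\sin\psi),\qquad\psi=j(\theta-\theta_0),
\end{equation}
where $c\ge0$ and
\begin{equation}\label{eq:rho}
\varrho=\frac{2j}{p\sigma+n}=\frac{p'\sigma+n}{2j}.
\end{equation}

\emph{Step 3: the leading mode.} By \ref{Q3}, $e^{\tau^*t}/C\le|z|\le Ce^{\tau t}$ for some $\tau^*,\tau>0$. Moreover, the values of $|z|$ are comparable on each piece of the cylinder of bounded length. On such a piece, $\int|\nabla z|^2$ is bounded by a multiple of the area of the image, hence by $C\sup|z|^2$.

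Suppose that $|z|\le Ce^{\tau t}$. Choose $\tau'\in(\tau+\gamma/2,\tau+\gamma)$ outside the spectrum of $\mathcal A$. Then $e^{-\tau't}\mathbf e$ is square integrable on the half-cylinder. The component of $\mathbf y$ along an eigenfunction solves $y'=\sigma y+e$, so it can be written as
\[
y=ae^{\sigma t}+\int_{-\infty}^te^{\sigma(t-t')}e(t')\de t'\quad\text{if }\sigma<\tau',\qquad y=y(t_0)e^{\sigma(t-t_0)}-\int_t^{t_0}e^{\sigma(t-t')}e(t')\de t'\quad\text{if }\sigma>\tau'.
\]
By Young's convolution inequality, the norm of each integral term in $L^2(e^{-2\tau't}\de t)$ is at most $|\sigma-\tau'|^{-1}$ times that of $e$. The decay of $z$ forces $a=0$ when $\sigma<\tau$. Summing over the eigenfunctions, we see that $z$ is a finite sum of modes \eqref{eq:mode} with $\tau\le\sigma<\tau'$, plus a remainder in $L^2(e^{-2\tau't}\de t\de\theta)$.

If no mode appears, the comparability of the values of $|z|$ gives $|z|\le Ce^{\tau't}$, and we repeat the argument with $\tau'$ in place of $\tau$. By the lower bound on $|z|$, this can happen only finitely many times. Hence there is a mode \eqref{eq:mode}, with $c>0$, such that
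\[
\|z-z_0\|_{L^2((t-1,t)\times(0,2\pi))}\le Ce^{(\sigma+\delta)t}.
\]
In particular $|z|\le Ce^{\sigma t}$. By \ref{Q3}, the maps $e^{-\sigma t}z(t+\cdot,\cdot)$ are then uniformly H\"older continuous on bounded sets. By interpolation, with a smaller $\delta$,
\begin{equation}\label{eq:asym}
z=z_0\big(1+O(e^{\delta t})\big)\quad\text{as }t\to-\infty.
\end{equation}
For fixed $t$, the curve $z_0$ winds $j-n/2$ times around the origin, while $z$ winds once. Therefore $2j=n+2=m$.

\emph{Step 4: back to the original variables.} By \eqref{eq:rho}, $n/m<\varrho<m/n$. Hence
\[
\partial_\theta\arg z_0\ge-\frac n2+\frac m2\min\{\varrho,1/\varrho\}>0.
\]
So $\log z_0$ is a smooth bi-Lipschitz function of $(t,\theta)\in\R^2$, with smooth inverse, and \eqref{eq:asym} can be inverted: $(t,\theta)=z_0^{-1}(z)+O(|z|^\delta)$.

We work on the universal cover of the punctured disc. There \eqref{eq:V} has the determination $V=e^{nt/p}e^{-in\theta/2}(1+O(|s|))$. Thus
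\[
V=V_0\big(1+O(|z|^\delta)\big),\qquad\text{where }V_0(z_0(t,\theta))=e^{nt/p}e^{-in\theta/2}.
\]
The field $V_0$ is smooth, nowhere zero, and homogeneous of degree $\beta=n/(p\sigma)$. Inserting $\sigma=n/(p\beta)$ and $2j=m$ in \eqref{eq:sigma} gives \eqref{eq:beta}. So $\alpha=1+\beta$ equals $\alpha_p(m)$.

By uniqueness, the local primitives of Lemma~\ref{lem:sign} patch together to a function $v$ on the cover, with $|v|=U$ and $\nabla v=V$. The field $V_0$ is the limit of $\varepsilon^{-\beta}V(\varepsilon\,\cdot)$ as $\varepsilon\to0^+$, so it is curl-free. Being homogeneous, it is the gradient of
\[
v_0=\frac1\alpha\,z\cdot V_0,\qquad v_0(z_0(t,\theta))=\frac c\alpha\,e^{(\sigma+n/p)t}\cos\psi.
\]
Write $v_0=r^\alpha\phi(\vartheta)$ in polar coordinates. The zeros of $\phi$ are simple, since $V_0\ne0$. Between two consecutive zeros, $\psi$ increases by $\pi$ and $\theta$ by $2\pi/m$. So $\vartheta=\arg z_0$ increases by $\pi-n\pi/m=2\pi/m$.

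Since $v\to0$ at the origin, integration along rays gives
\[
v=v_0+O(r^{\alpha+\delta}),\qquad\nabla v=\nabla v_0+O(r^{\alpha-1+\delta}).
\]
The first relation is \eqref{eq:expansion}. By the two relations and the implicit function theorem, near the origin $\Gamma$ consists of $m$ graphs $\vartheta=\vartheta_l(r)$. They satisfy $|\vartheta_l(r)-\vartheta_l^0|+r|\vartheta_l'(r)|\le Cr^\delta$, where the $\vartheta_l^0$ are the zeros of $\phi$. These arcs are $C^1$ up to the origin and meet there with equal angles.
\end{proof}

\subsection{Boundary points}

\begin{corollary}[Structure at the boundary]\label{cor:bdry}
Let $\partial\Omega$ be of class $C^3$. Let $U\not\equiv0$ be almost stationary in $\Omega$, Lipschitz in $\overline\Omega$ and zero on $\partial\Omega$. Assume that \eqref{eq:stat} holds for all admissible fields. Then the closure of $\{U=0\}\cap\Omega$ is as described in Theorem~\ref{thm:main}(iv).
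\end{corollary}

\begin{proof}
Near a boundary point, $\Omega$ is the image of the upper half $B^+$ of a disc $B$ under a conformal map $\varphi$. By the Kellogg--Warschawski theorem, we may take $\varphi$ to be a $C^2$ diffeomorphism up to the flat side.

Put $\tilde U=U\circ\varphi$ and $\rho=|\varphi'|^{2-p}$. In these coordinates the energy is $\int\rho|\nabla\tilde U|^p$. Let $Y\in C^1_c(B;\R^2)$ be tangent to the flat side. Along its flow, the derivative of the energy is
\[
-\int_{B^+}\rho\,T(\tilde U):DY\de x+\int_{B^+}|\nabla\tilde U|^p\,Y\cdot\nabla\rho\de x.
\]
The push-forward of $Y$ extends to an admissible field. By \eqref{eq:inner} and our assumption, this derivative is thus bounded in modulus by $C\int_{B^+}(|\nabla\tilde U|^p+\tilde U^p)|Y|$. Replacing $Y$ by $Y/\rho$, we find that $\tilde U$ satisfies \eqref{eq:stat} in $B^+$ for all such $Y$.

Extend $\tilde U$ evenly to $B$, and let $\Sigma$ be the reflection across the flat side. For any $X\in C^1_c(B;\R^2)$, the field $Y=X+\Sigma X\circ\Sigma$ is tangent to that side, and
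\[
\int_BT(\tilde U):DX\de x=\int_{B^+}T(\tilde U):DY\de x.
\]
So the extension is almost stationary in $B$. By Theorem~\ref{thm:local}, its zero set is an equiangular network containing the flat side. Since $\varphi$ preserves angles, the conclusion follows from the compactness of $\overline\Omega$.
\end{proof}

\begin{remark}[Other settings]
A positive $C^1$ weight in the energy only changes the constant in \eqref{eq:stat}, as the last proof shows. In isothermal coordinates, Theorem~\ref{thm:local} therefore applies on any smooth Riemannian surface as well.
\end{remark}

\section{Regularity of minimizers}\label{sec:reg}

We first describe Pareto minimizers. We then show that every minimizer of \eqref{eq:L} comes from one of them.

\subsection{Counting the junctions}

\begin{lemma}\label{lem:euler}
Let $\Gamma\subset\Omega$ be an equiangular network such that $\Omega\setminus\Gamma$ has $N\ge2$ components. If each arc separates two different components, then $\sum_x(m(x)-2)\le2N-4$.
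\end{lemma}

\begin{proof}
Take any non-empty finite set $S$ of junctions. In each component choose a point. Join it to the tip of each sector that this component has at a point of $S$, using arcs that run inside the component and are disjoint except at their ends. Discarding isolated vertices, we get a plane bipartite multigraph with at most $\#S+N$ vertices and with $\sum_{x\in S}m(x)$ edges.

Consecutive edges at a point of $S$ lead to different vertices. So, in each connected component of the multigraph, every face has at least four sides. Euler's formula then gives $\sum_{x\in S}m(x)\le2(\#S+N)-4$.
\end{proof}

\subsection{Structure of Pareto minimizers}

\begin{proposition}\label{prop:pareto}
Let $u$ be a normalized Pareto minimizer. Then the functions $u_i$ and the sets $D_i=\{u_i>0\}$ have all the properties listed in Theorem~\ref{thm:main} that do not involve $\E$.
\end{proposition}

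\begin{proof}
Let $c_i$, $w_i$ and $U$ be as in Proposition~\ref{prop:mult}. We have $|\sum_if_i\nabla w_i|\le C(|\nabla U|^p+U^p)$. So, by Corollary~\ref{cor:lip} and \eqref{eq:statw}, $U\not\equiv0$ is almost stationary. By Theorem~\ref{thm:local}, $\{U=0\}$ is an equiangular network, and in particular it is negligible. If $c_i$ were zero, $U$ would vanish a.e.\ on $\{u_i>0\}$. Hence all the $c_i$ are positive, each $u_i$ is locally Lipschitz, and $\Gamma=\{U=0\}$. The expansions are given by Theorem~\ref{thm:local}, and (iv) by Corollaries~\ref{cor:lip} and~\ref{cor:bdry}.

Suppose that $D_i$ is the disjoint union of two non-empty open sets. The restrictions of $u_i$ to them are locally Lipschitz and lie between $0$ and $u_i$, so they belong to $W^{1,p}_0(\Omega)$. One of the two has Rayleigh quotient at most $\tau_i$. Substituting it for $u_i$, we get a Pareto minimizer that vanishes on an open set, which we have just excluded. So $D_i$ is connected.

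Let $x\in\Gamma$ with $m(x)=2$. If $D_i$ were on both sides of $\Gamma$ at $x$, then \eqref{eq:extr} would make $U=\hat w_i$ a non-negative $p$-superharmonic function near $x$. As $U(x)=0$, this contradicts the strong minimum principle. So the two sides belong to $D_i$ and $D_j$ with $i\ne j$, and Lemma~\ref{lem:euler} applies.

Near $x$, the function $v$ of Theorem~\ref{thm:local} is $w_i-w_j$, up to its sign. This gives the equality of the gradients in (iii). By \eqref{eq:extr},
\begin{equation}\label{eq:across}
-\Delta_pv=\tau_iv_+^{p-1}-\tau_jv_-^{p-1}\quad\text{near }x.
\end{equation}
The right-hand side is H\"older continuous and $\nabla v\ne0$. By Schauder theory $v$ is $C^2$, and so is $\Gamma$ near $x$.
\end{proof}

\subsection{General reference functions}

\begin{lemma}[Strict improvement]\label{lem:strict}
If an $N$-function $u$ is not a Pareto minimizer, then there is an $N$-function $v$ with $R(v_i)<R(u_i)$ for all $i$.
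\end{lemma}

\begin{proof}
Let $u'$ be a normalized Pareto minimizer with $R(u_i')\le R(u_i)$ for all $i$. At least one of these inequalities is strict, say the one for $i=N$. For $X\in C^1_c(\Omega;\R^2)$, let $\ell_i(X)$ be the derivative of $R(u_i'\circ\psi_t^{-1})$ at $t=0$. By \eqref{eq:inner},
\[
\ell_i(X)=-\int T(u_i'):DX\de x+pR(u_i')\int(u_i')^{p-1}\nabla u_i'\cdot X\de x.
\]
If some $X$ satisfies $\ell_i(X)<0$ for all $i<N$, we take $v=u'\circ\psi_t^{-1}$ with $t>0$ small.

Otherwise, the range of $(\ell_1,\dots,\ell_{N-1})$ misses the open negative orthant. By separation, there are $b_i\ge0$, not all zero, with $\sum_{i<N}b_i\ell_i=0$. By Proposition~\ref{prop:pareto}, the $u_i'$ are locally Lipschitz and $C^1$ where positive. So $\sum_{i<N}b_i^{1/p}u_i'$ is almost stationary and not identically zero. It vanishes on the open set $\{u_N'>0\}$, against Theorem~\ref{thm:local}.
\end{proof}

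\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $u$ were not a Pareto minimizer, the positivity sets of the $N$-function $v$ of Lemma~\ref{lem:strict} would form an $N$-set with
\[
\lambda_{1,p}(\{v_i>0\})\le R(v_i)<\lambda_{1,p}(\E_i)\quad\text{for all }i.
\]
By \eqref{eq:Phi}, this contradicts the minimality of $\E$. So Proposition~\ref{prop:pareto} applies. Finally, up to negligible sets, we have $D_i\subset\E_i$ and the sets $D_i$ cover $\Omega$. Hence $\E_i=D_i$.
\end{proof}

\begin{remark}[The order at a triple junction]
By \eqref{eq:beta},
\[
\alpha_p(3)=1+\frac{p+\sqrt{p^2+32(p-1)}}{16(p-1)}.
\]
This equals $3/2$ for $p=2$ and tends to $9/8$ as $p\to\infty$. It diverges as $p\to1^+$, which is consistent with the empty regions that replace the triple junctions in planar Cheeger clusters \cite{Ca,BF}.
\end{remark}

\section{Relation with the eigenvalue problem}\label{sec:eig}

\subsection{Unique continuation}

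\begin{proof}[Proof of Theorem~\ref{thm:ucp}]
Under \eqref{eq:ineq}, $u$ is locally bounded \cite{Se} and of class $C^1$ \cite{DB,To}. So $f=-\Delta_pu$ is locally bounded. We regard $f$ as a given function. By convexity, $u$ minimizes $\int\frac1p|\nabla v|^p-fv$ with respect to compactly supported perturbations. By \eqref{eq:inner},
\[
\int T(u):DX\de x=p\int f\,\nabla u\cdot X\de x\quad\text{for all }X\in C^1_c(G;\R^2).
\]
We have $T(|u|)=T(u)$ a.e., and $|f||\nabla u|\le C(|\nabla u|^p+|u|^p)$. Hence $|u|$ is almost stationary, and Theorem~\ref{thm:local} applies.

At a point with $m(x)=2$ we have $|u|=|v|$, with $\nabla v\neq0$. Since $u$ is $C^1$, this forces $u=v$ or $u=-v$. So the gradient of $u$ does not vanish there, and $u$ changes sign across each arc. In particular, all the $m(x)$ are even.
\end{proof}

\subsection{Nodal domains}

Let $\mathcal F_k$ be the family of compact symmetric subsets of the manifold $\{v\in W^{1,p}_0(\Omega):\|v\|_{L^p}=1\}$ having Krasnoselskii genus at least $k$. The \emph{variational eigenvalues} are
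\begin{equation}\label{eq:var}
\lambda_{k,p}(\Omega)=\inf_{A\in\mathcal F_k}\max_{v\in A}R(v).
\end{equation}
What follows holds equally if only odd continuous images of $\mathbb S^{k-1}$ are allowed, as in \cite{DR}.

\begin{lemma}\label{lem:span}
Let $v_1,\dots,v_k\in W^{1,p}_0(\Omega)\setminus\{0\}$ satisfy $v_iv_j=0$ for $i\neq j$, and $R(v_i)=\lambda\le\lambda_{k,p}(\Omega)$ for all $i$. Then some linear combination of the $v_i$ is an eigenfunction with eigenvalue $\lambda$, and $\bigcup_i\{v_i\ne0\}$ has full measure in $\Omega$.
\end{lemma}

\begin{proof}
The normalized combinations of the $v_i$ form a set $A\in\mathcal F_k$, on which $R\equiv\lambda$. Suppose that $R'\ne0$ on $A$. By compactness, there is an odd continuous map $Y\colon A\to W^{1,p}_0(\Omega)$ with $R'(v)Y(v)<0$ on $A$. For small $t>0$, the normalized functions $v+tY(v)$ form a set in $\mathcal F_k$ on which $\max R<\lambda$. This is impossible, so $A$ contains an eigenfunction. By Theorem~\ref{thm:ucp}, its zero set is negligible.
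\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:courant}]
The restriction of the eigenfunction to a nodal domain belongs to $W^{1,p}_0(\Omega)$. Testing the equation with it shows that its Rayleigh quotient is $\lambda$. If there were more than $k$ nodal domains, any $k$ of these restrictions would contradict Lemma~\ref{lem:span}. The bound on the junctions follows from Theorem~\ref{thm:ucp} and Lemma~\ref{lem:euler}.
\end{proof}

In particular, the gradient of a second eigenfunction never vanishes on its nodal set in $\Omega$.

\subsection{Minimal partitions and nodal partitions}

We conclude by extending to every $p$ the following results, proved in \cite{HHT} for $p=2$.

\begin{corollary}
Let $d=2$ and $\Phi=\|\cdot\|_\infty$, and write $\Ls=\Ls^{\Phi,N}_{1,p}(\Omega)$.
\begin{enumerate}[label=(\roman*)]
\item All the chambers of a minimizer have first $p$-eigenvalue equal to $\Ls$.
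\item If the chambers of a minimizer can be two-colored so that each arc separates different colors, then they are the nodal domains of an eigenfunction.
\item We have $\lambda_{N,p}(\Omega)\le\Ls$. Equality holds if and only if $\lambda_{N,p}(\Omega)$ has an eigenfunction with $N$ nodal domains. In that case, the chambers of every minimizer are the nodal domains of such an eigenfunction.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Suppose that $\lambda_{1,p}(\E_i)<\Ls$. For small $t>0$, replacing $\E_i$ by $\{u_i>t\}$ gives another minimizer. Since $u_i$ is continuous and vanishes somewhere in $\Omega$, this minimizer leaves a non-empty open set uncovered, against Theorem~\ref{thm:main}.

(ii) Choose signs according to the colors, and set $v=\sum_i\pm c_iu_i$. By (i) and \eqref{eq:across}, $v$ solves $-\Delta_pv=\Ls|v|^{p-2}v$ away from the junctions. These are finitely many points, and they are removable because $v$ is locally Lipschitz.

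(iii) By (i), $R\equiv\Ls$ on the span of the $u_i$, which gives the inequality. Assume that equality holds. By Lemma~\ref{lem:span}, some combination of the $u_i$ is an eigenfunction. By Theorem~\ref{thm:ucp}, none of its coefficients vanishes, so its nodal domains are the sets $D_i$. Conversely, the $N$ nodal domains of an eigenfunction for $\lambda_{N,p}(\Omega)$ form an $N$-set, and hence $\Ls\le\lambda_{N,p}(\Omega)$.
\end{proof}

\end{document}
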